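\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{situ}[thm]{Situation}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\DM}{\mathbf{DM}}
\newcommand{\Chow}{\mathbf{Chow}}
\newcommand{\Mot}{\mathbf{Mot}}
\newcommand{\Kb}{\mathrm{K}^{\mathrm{b}}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\id}{\mathrm{id}}
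\newcommand{\der}{\mathrm{der}}
\newcommand{\wc}{\mathrm{wc}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}

\begin{document}

\title[Conservativity and the Hodge conjecture]
{Conservativity implies the Hodge conjecture\\ for abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the conservativity conjecture for the Betti realization
implies the Hodge conjecture for all complex abelian varieties. Only its
weakest form is needed, namely that a Chow motive over $\C$ without
cohomology is zero, and none of the standard conjectures is assumed.
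In particular, the Hodge conjecture for abelian varieties follows from
Ayoub's conjecture on the realization with values in comodules over the
motivic Hopf algebra, whether or not this Hopf algebra is classical.
The main step shows, under the same hypothesis, that a flat class on a
projective base stays algebraic under deformation when the first cohomology
of its local system vanishes. Its proof compares the Betti realization with
all the other super fibre functors of a category of motives.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $k$ be a subfield of $\C$. In \cite{Ayo23}, Ayoub attaches a motivic Hopf
algebroid to every Weil cohomology theory and proves that it is connective
for the classical theories. He also predicts that constructible motives embed
fully faithfully in its comodules \cite[Conjecture 4.12]{Ayo23}. For Betti
cohomology over $k$, this prediction contains the conservativity conjecture
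\cite[\S2]{Ayo17}, and in particular the following statement.
\begin{enumerate}
\item[(C)] \emph{A Chow motive over $\C$, with rational coefficients, whose
Betti cohomology vanishes is zero.}
\end{enumerate}
Statement (C) generalizes Bloch's conjecture on surfaces of geometric genus
zero. It says that certain cycles, which are given in advance, are rationally
trivial. We show that it also forces the existence of cycles.

\begin{thm*}
Assume {\rm (C)}. Then, on every complex abelian variety, every rational Hodge
class is a rational linear combination of classes of algebraic cycles.
\end{thm*}

The Hodge conjecture for abelian varieties is known in dimension at most five
after the work of Markman \cite{Mar25}, and a proof for abelian varieties of CM
type is given in the recent preprint \cite{OAI26}. The general case is open,
and it is not known to follow from the CM case; see \cite[\S2]{HTS26}. We use
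neither \cite{Mar25} nor \cite{OAI26}. Deligne \cite{Del82} showed that the
general case follows from the variational Hodge conjecture. Abdulali
\cite{Abd94} and Andr\'e \cite{And96} deduced it from standard conjectures of
Lefschetz type for the total spaces of families of abelian varieties. These
hypotheses are themselves assertions that certain classes are algebraic.

Conservativity on Chow motives is known to give the standard conjecture of
Lefschetz type for a variety whose K\"unneth projectors are algebraic; see for
instance \cite[Remark 5]{Mil20}. This does not suffice here. If $\V$ is the
local system of an abelian scheme over a curve $C$, no cycle is known in
general to separate $H^0(C,\V)$ from $H^1(C,\V)$. Indeed, conservativity is
not even known to separate even from odd cohomology, that is, to imply
Kimura's conjecture; see \cite[\S2]{Bon18}.

Our proof has two parts. The first one removes the odd cohomology. After a
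restriction of scalars along a totally real field, Deligne's deformations can
be carried out over a smooth projective surface $S$ whose fundamental group is
a product of irreducible lattices of higher rank. A theorem of Margulis then
gives $H^1(S,\V)=0$, and hence $H^3(S,\V)=0$. This is done in Section
\ref{sect:families}. Restriction of scalars and linear sections of the
Baily--Borel compactification are used in the same spirit in
\cite[\S6.3]{And96} to produce complete curves.

The second part is Theorem \ref{thm:deformation}, which deduces from (C) the
variational Hodge conjecture over such a base. Let $R$, $Q$ and $P$ be the
motives which compute the cohomology of $\V$ on $S$, on an ample curve
$C\subset S$ and at a point $x\in C$. We need an algebraic section of the
restriction $\rho:R\to P$ over its image. We degenerate double covers of $C$
and of $S$, whose anti-invariant motives are finite dimensional by (C), and we
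obtain the identity
$$\dim w(Q)^+=2\cdot \rk w(\rho)$$
for \emph{every} tensor functor $w$ with values in super vector spaces. As a
function of $w$, the left hand side is upper semicontinuous, and the right
hand side is lower semicontinuous because $R$ and $P$ are even. Both are
therefore constant, and Cramer's rule yields the section. Section
\ref{sect:ranks} makes this argument precise, and Section \ref{sect:nearby}
computes the degenerations. The idea of transporting finite dimensionality by
nearby cycles is due to Ayoub \cite{Ayo07b}, and Bondarko \cite{Bon18}
transports it by the weight complex functor. The two parts are put together in
Section \ref{sect:main}.

The theorem is an implication between open conjectures. We do not prove (C),
and our method does not derive the standard conjectures from it.

\subsection*{Notations and conventions}$\,$

\subsubsection*{Tensor categories}
A \emph{tensor category} is a small, $\Q$-linear, idempotent complete
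symmetric monoidal category in which every object is dualizable. Stable tensor
$\infty$-categories are defined in the same way, following \cite{Lur}. Tensor
functors are $\Q$-linear and symmetric monoidal, and they are exact in the
stable setting. We write $\one$ for the unit, $\dim V\in\End(\one)$ for the
trace of $\id_V$, and $S_{\lambda}$ for the Schur functor of a Young diagram
$\lambda$. If $\mathcal{C}$ is a tensor category, $\Kb(\mathcal{C})$ is the
stable tensor $\infty$-category of bounded complexes in $\mathcal{C}$. A
\emph{super fibre functor} is a tensor functor to finite dimensional super
vector spaces $U=U^+\oplus U^-$ over a field of characteristic zero. It is not
required to be faithful.

\subsubsection*{Motives}
All coefficients are rational. We write $\DM(S)$ for the $\infty$-category
denoted by $\mathbf{SH}_{\text{\'et}}(S;\Q)$ in \cite{Ayo23}, and
$\DM_{\ct}(S)$ for its constructible objects; see \cite{Ayo07a,CD19} for the
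six operations. A \emph{smooth Chow motive} over $S$ is a direct summand of a
finite sum of objects $f_*\one(p)[2p]$, with $f$ smooth and projective. It is
dualizable, and its dual is again a smooth Chow motive. Over a field, these
objects form the usual category of Chow motives. We denote by $\Chow$ and
$\Mot$ the categories of Chow motives and of homological motives over $\C$,
and we set $L=\one(-1)[-2]$. Betti cohomology $H$, graded by the parity of the
degree, is a faithful super fibre functor on $\Mot$. We omit Tate twists in
Betti cohomology. We use Bondarko's weight complex functor \cite{Bon10}
$$\wc:\DM_{\ct}(\C)\to \Kb(\Chow).$$
It is exact, it is the obvious embedding on $\Chow$, and it is a tensor
functor by \cite{Aok20}.

\subsubsection*{Abelian varieties}
Abelian varieties are complex and are taken up to isogeny. If $V=H_1(A,\Q)$,
we identify $H^n(A,\Q)$ with $\bigwedge^nV^{\vee}$. Given a number field $E$,
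we write $A\otimes E$ for the abelian variety with Hodge structure
$V\otimes E$; it is a power of $A$.

\section{Super fibre functors and constancy of ranks}
\label{sect:ranks}

This section is purely categorical. Its goal is Theorem \ref{thm:ranks}.

\begin{dfn}
\label{dfn:even}
An object $V$ is \emph{even} if there is an integer $n\geq 0$ such that
$\dim V=n$ and $\bigwedge^{n+1}V=0$. A stable tensor $\infty$-category is
\emph{evenly generated} if it is generated, as a thick subcategory, by the
tensor products of finitely many even objects and their duals.
\end{dfn}

Tensor functors preserve even objects. A super vector space $U$ is even if and
only if $U^-=0$. In particular, a homological motive without odd cohomology is
even.

\begin{nota}
A \emph{periodic field} is a commutative $\Q$-algebra $E$ in spectra such that
$\pi_*E=F[u^{\pm 1}]$, with $F$ a field and $u$ of degree $2$. Every graded
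$\pi_*E$-module is free. Hence $\pi_0\oplus\pi_1$ is a super fibre functor on
the homotopy category of $\Perf(E)$, and it detects the zero object.
\end{nota}

The following proposition provides enough functors of this kind. Its first
step adapts an argument of Deligne \cite[\S7]{Del90}. For the second one,
compare with \cite{Mat17}.

\begin{prop}
\label{prop:enough}
Let $\mathcal{T}$ be an evenly generated stable tensor $\infty$-category, and
let $X\in\mathcal{T}$ be a nonzero object. There are a periodic field $E$ and
a tensor functor $W:\mathcal{T}\to\Perf(E)$ such that $W(X)\neq 0$.
\end{prop}

\begin{proof}
\emph{Step 1: splitting the even objects.}
Let $V$ be even of dimension $n\geq 1$. Consider the free commutative algebra
$B=\Sym(V\oplus V^{\vee})$ in $\Ind(\mathcal{T})$ and the element
$c:\one\to V\otimes V^{\vee}\to B$ given by coevaluation. Set $A=B[c^{-1}]$.
The tautological morphisms $A\to A\otimes V\to A$ have composite $c$, so that
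$A\otimes V\simeq A\oplus V'$. We have $\dim V'=n-1$, and $\bigwedge^n V'$ is a
summand of $\bigwedge^{n+1}(A\otimes V)=0$. Thus the $A$-module $V'$ is even.

We claim that $A\otimes X\neq 0$. The element $c^m$ is the coevaluation of
$\Sym^mV$, and
$$\dim\Sym^mV=\binom{n+m-1}{m}$$
is invertible. Hence $c^m:\one\to B$ admits a retraction, and
$c^m\otimes\id_X$ is nonzero for every $m$. Since $X$ is compact, the morphism
$X\to A\otimes X$ is nonzero. This proves the claim.

We may therefore replace $\mathcal{T}$ by the $\infty$-category of compact
$A$-modules, and $X$ by $A\otimes X$. An even object of dimension $0$ is zero.
So, after finitely many such replacements, all the even generators are sums of
copies of $\one$. Then $\mathcal{T}=\Perf(E)$ for a commutative $\Q$-algebra
$E$, by \cite[Proposition 7.1.2.7]{Lur}.

\emph{Step 2: passing to a periodic field.}
Call a commutative $E$-algebra $E'$ admissible if $X\otimes_EE'\neq 0$.
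Admissible algebras are stable under filtered colimits, because $X$ is
compact. The algebra $E\otimes\Q[u^{\pm 1}]$, with $u$ of degree $2$, is
admissible, and we replace $E$ by it. Let $E'$ be admissible and put
$X'=X\otimes_EE'$.

Given $a\in\pi_0E'$, the algebra $E'\otimes_{\Q[a]}\Q$ is the cofibre of $a$ as
a module. If it is not admissible, then $a$ acts invertibly on $X'$, and
$E'[a^{-1}]$ is admissible. Given $a\in\pi_1E'$, let $\Lambda\to E'$ be the
corresponding morphism from the free commutative $\Q$-algebra on a generator
of degree $1$. The $\Lambda$-module $\Lambda$ is an extension of $\Q$ by
$\Q[1]$. Hence $X'\otimes_{\Lambda}\Q\neq 0$, and $E'\otimes_{\Lambda}\Q$ is
admissible.

By transfinite induction, there is thus an admissible $E'$-algebra in which
every element of $\pi_0E'$ becomes zero or invertible, and every element of
$\pi_1E'$ becomes zero. We repeat this operation countably many times. The
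colimit is an admissible periodic field.
\end{proof}

\begin{thm}
\label{thm:ranks}
Let $\mathcal{C}$ be a tensor category with $\End(\one)=\Q$, such that
$\Kb(\mathcal{C})$ is evenly generated. Let $\rho:R\to P$ be a morphism between
even objects of $\mathcal{C}$. Assume that there is an object
$Q\in\mathcal{C}$ such that
\begin{equation}
\label{eq:identity}
\dim w(Q)^+=2\cdot\rk w(\rho)
\end{equation}
for every super fibre functor $w$ on $\mathcal{C}$. Let $H$ be a super fibre
functor on $\mathcal{C}$. Then there is a morphism $g:P\to R$ such that
$H(\rho\circ g\circ\rho)=H(\rho)$.
\end{thm}

\begin{proof}
Put $r=\rk H(\rho)$. We may assume that $r\geq 1$.

\emph{Step 1: two objects with complementary supports.}
Set $F=\bigwedge^rR\otimes(\bigwedge^rP)^{\vee}$, and let $\epsilon:F\to\one$
correspond to $\bigwedge^r\rho$. For every super fibre functor $w$, the space
$w(F)$ is even of dimension $m=\dim F\geq 1$, and $w(\epsilon)\neq 0$ if and
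only if $\rk w(\rho)\geq r$. By \eqref{eq:identity}, $H(Q)$ has dimension
$(2r|b)$ for some $b$. Let $\lambda$ be the rectangle with $2r$ rows and $b$
columns. We define two objects of $\Kb(\mathcal{C})$:
$$X=\Sym^m(\cofib(\epsilon))\qquad\text{and}\qquad Y=S_{\lambda}(Q).$$

Let $W:\Kb(\mathcal{C})\to\Perf(E)$ be a tensor functor, with $E$ a periodic
field. Let $w$ be the induced super fibre functor on $\mathcal{C}$, and put
$s=\rk w(\rho)$. The homotopy of $W(\cofib(\epsilon))$ has dimension $(0|m-1)$
if $s\geq r$, and $(1|m)$ if $s<r$. Therefore
$$W(X)=0\quad\Longleftrightarrow\quad s\geq r.$$
The difference $\dim w(Q)^+-\dim w(Q)^-$ equals $\dim Q=2r-b$. So, by
\eqref{eq:identity}, $w(Q)$ has dimension $(2s|b+2s-2r)$. A Schur functor kills
a space of dimension $(i|j)$ exactly when its diagram contains the box in row
$i+1$ and column $j+1$ \cite[Corollaire 1.9]{Del02}. Therefore
$$W(Y)=0\quad\Longleftrightarrow\quad s<r.$$

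Thus every $W$ kills exactly one of $X$ and $Y$. Proposition
\ref{prop:enough} gives $X\otimes Y=0$. It also shows that the thick tensor
ideal generated by $X$ and $Y$ contains $\one$. Otherwise we could apply it to
the unit of the idempotent completion of the Verdier quotient by this ideal,
and find a functor $W$ killing both objects.

\emph{Step 2: the object $X$ is zero.}
This is an instance of Balmer's connectedness theorem \cite{Bal07}, and we
recall the argument. Let $\mathcal{X}$ and $\mathcal{Y}$ be the thick tensor
ideals generated by $X$ and by $Y$. They are stable under duals, since
$x^{\vee}$ is a retract of $x^{\vee}\otimes x\otimes x^{\vee}$. As
$\mathcal{X}\otimes\mathcal{Y}=0$, there is no nonzero morphism between an
object of $\mathcal{X}$ and an object of $\mathcal{Y}$, in either direction.
The ideal generated by $X$ and $Y$ thus consists of the retracts of the sums
$x\oplus y$, with $x\in\mathcal{X}$ and $y\in\mathcal{Y}$. So
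$\id_{\one}=a+a'$, where $a,a'\in\Q$ factor through some such $x$ and $y$
respectively. The complex $H(X)$ is acyclic, because $H(\epsilon)\neq 0$.
Hence $H(x)$ is acyclic and $a=0$. It follows that $\one$ is a retract of $y$,
and that $X$ is a retract of $X\otimes y=0$.

\emph{Step 3: Cramer's rule.}
The object $X$ is the Koszul complex
$$\textstyle\bigwedge^mF\to\cdots\to\bigwedge^2F\to F
\xrightarrow{\epsilon}\one.$$
Since it is contractible, $\epsilon$ has a section. This section is a morphism
$\sigma:\bigwedge^rP\to\bigwedge^rR$ with
$\tr(\sigma\circ\bigwedge^r\rho)=1$. View $\sigma$ as a morphism
$P^{\otimes r}\to R^{\otimes r}$, and let $g:P\to R$ be $r$ times the partial
trace, over $R^{\otimes r-1}$, of
$$\sigma\circ(\id_P\otimes\rho^{\otimes r-1}):
P\otimes R^{\otimes r-1}\to R\otimes R^{\otimes r-1}.$$
We now apply $H$ and drop it from the notation. For a linear map $\xi:R\to P$,
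we have
$$\tr(g\xi)=\frac{d}{de}\Big|_{e=0}
\tr\left(\sigma\circ{\textstyle\bigwedge^r}(\rho+e\xi)\right).$$
Take $\xi=\rho v\rho$, where $v:P\to R$ is any linear map. The endomorphism
$\rho v$ takes its values in the image of $\rho$, which has dimension $r$.
Hence
$${\textstyle\bigwedge^r}\big((1+e\rho v)\rho\big)=
\det(1+e\rho v)\cdot{\textstyle\bigwedge^r}\rho.$$
We obtain $\tr(\rho g\rho\, v)=\tr(\rho\, v)$ for all $v$, and so
$\rho g\rho=\rho$.
\end{proof}

\section{Nearby motives of double covers}
\label{sect:nearby}

In this section, $(T,0)$ is a smooth connected pointed complex curve with a
local parameter $t$ and generic point $\eta$. We set
$T^*=T\smallsetminus\{0\}$, and we shrink $T$ around $0$ whenever this is
convenient.

\begin{rmk}
\label{rmk:Psi}
Let $g:X\to T$ be a quasi-projective morphism, and let $j:X^*\to X$ and
$i:X_0\to X$ be the inclusions of the parts over $T^*$ and over $0$. Ayoub
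\cite[Chapitre 3]{Ayo07a} constructs an exact, right-lax symmetric monoidal
functor $\Psi_g:\DM(X^*)\to\DM(X_0)$ and a monoidal transformation
$e:i^*\to\Psi_gj^*$. We use the following properties; see also \cite{Ayo07b}.
\begin{enumerate}
\item The functors $\Psi_g$ and the transformations $e$ commute with smooth
inverse images and projective direct images. The morphism
$e:\one\to\Psi_g\one$ is invertible where $g$ is smooth.

\item For $g=\id_T$, we obtain a tensor functor
$\Psi:\DM_{\ct}(\eta)\to\DM_{\ct}(\C)$ \cite[\S3.5]{Ayo07a}.

\item Suppose that $X$ is smooth and that $X_0$ is a reduced divisor with
simple normal crossings. Let $Y_1$ be a component of $X_0$, and let
$v:Y_1^{\circ}\to Y_1$ be the complement of the other components. Then
$(\Psi_g\one)|_{Y_1}\to v_*((\Psi_g\one)|_{Y_1^{\circ}})$ is invertible
\cite[Th\'eor\`eme 3.3.10]{Ayo07a}.
\end{enumerate}
The functor $\Psi_gj^*$ is right-lax $\DM(X)$-linear. It follows formally that
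$i^*M\otimes\Psi_g\one\simeq\Psi_gj^*M$ for every dualizable $M\in\DM(X)$.
\end{rmk}

\begin{nota}
Let $M$ be a smooth Chow motive over a complex variety $S$. Let $Z$ be a
projective variety over a field, with structural morphism $\pi$ and with a
given morphism to $S$. We write $h(Z,M)=\pi_*(M|_Z)$. This is a Chow motive if
$Z$ is smooth. We say that $M$ \emph{realizes a local system} $\V$ if its Betti
realization is $\V$ placed in degree $0$. For a complex variety $Z$, the Betti
cohomology of $h(Z,M)$ is then $H^*(Z,\V)$.
\end{nota}

\begin{situ}
\label{situ:cover}
Let $Y$ be a smooth connected projective complex variety of dimension $d$, and
let $M$ be a smooth Chow motive over $Y$ realizing a local system $\V$. Let
$q:X\to Y\times T$ be a projective morphism, with $X$ smooth, satisfying the
following conditions.
\begin{enumerate}
\item Over $T^*$, the morphism $q$ is a double cover whose branch divisor is
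smooth and relatively ample over $T^*$.

\item The fibre $X_0$ is a reduced divisor with two smooth components $Y_1$ and
$Y_2$, which meet transversally along a subvariety $Z$. The morphism
$Y_1\to Y$ is an isomorphism.
\end{enumerate}
We denote by $N$ the part of $h(X_{\eta},M)$ which is anti-invariant under the
involution of the cover. It is a Chow motive over $\C(T)$.
\end{situ}

The next lemma is the only place where (C) is used.

\begin{lemma}
\label{lemma:even}
In Situation \ref{situ:cover}, the cohomology of $N$ is concentrated in degree
$d$. If {\rm (C)} holds, then $N[d]$ is even. If $M\simeq M^{\vee}$, then
$N^{\vee}\simeq N\otimes L^{-d}$.
\end{lemma}

\begin{proof}
By smooth and proper base change, the Betti numbers of $N$ can be computed at
a closed point of $T^*$. Let $u:U\to Y$ be the complement of the branch divisor
at this point, and let $\chi$ be the rank one local system on $U$ defined by
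the cover. Its local monodromy is $-1$, so $u_!\chi=Ru_*\chi$. The
anti-invariant cohomology is therefore
$$H^*_c(U,\V\otimes\chi)=H^*(U,\V\otimes\chi).$$
Since $U$ is smooth and affine, it is concentrated in degree $d$. Let $n$ be
its dimension, so that $\dim N[d]=n$.

Up to a shift, $\bigwedge^{n+1}(N[d])$ is the Chow motive $\bigwedge^{n+1}N$ if
$d$ is even, and $\Sym^{n+1}N$ if $d$ is odd. This Chow motive has no
$\ell$-adic cohomology. Choose an embedding of abstract fields $\C(T)\to\C$.
By (C), the motive vanishes after this base change. Extension of the ground
field is injective on rational Chow groups, so the motive is zero.

The last assertion is Poincar\'e duality on $X_{\eta}$, which is compatible
with the involution.
\end{proof}

\begin{prop}
\label{prop:complex}
In Situation \ref{situ:cover}, the object $\wc(\Psi N)$ is equivalent to a
complex
$$h(Z,M)\otimes L\to h(Y_2,M)\to h(Z,M),$$
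placed in degrees $-1$, $0$ and $1$, whose second differential is the
restriction.
\end{prop}

\begin{proof}
Let $g:X\to T$ be the projection. By Remark \ref{rmk:Psi}(1), the cofibre of
$e:\one\to\Psi_g\one$ is supported on $Z$. By Remark \ref{rmk:Psi}(3), the
restriction of $e$ to $Y_1$ is the unit $\one\to v_*\one$, where $v$ is the
inclusion of $Y_1\smallsetminus Z$. By purity, the cofibre of $e$ is thus the
direct image of $\one_Z(-1)[-1]$. We tensor with $M$ and take the direct image
to the point. This gives a cofibre sequence
$$h(X_0,M)\to\Psi h(X_{\eta},M)\to h(Z,M)\otimes L[1].$$

The motive $N$ is the cofibre of $q^*:h(Y_{\eta},M)\to h(X_{\eta},M)$, and
$\Psi h(Y_{\eta},M)=h(Y,M)$. Hence $\Psi N$ is the cofibre of the composite
$$h(Y,M)\to h(X_0,M)\to\Psi h(X_{\eta},M).$$
Let $G$ be the cofibre of the first arrow. We obtain a cofibre sequence
$$h(Z,M)\otimes L\to G\to\Psi N.$$
Since $Y_1\simeq Y$, restriction to $Y_1$ is a retraction of
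$h(Y,M)\to h(X_0,M)$. Using the closed cover $X_0=Y_1\cup Y_2$, we find
$$G\simeq\fib\big(h(X_0,M)\to h(Y_1,M)\big)
\simeq\fib\big(h(Y_2,M)\to h(Z,M)\big).$$
So $\wc(G)$ is the complex $h(Y_2,M)\to h(Z,M)$ in degrees $0$ and $1$, and
$\wc(\Psi N)$ is the cone of a morphism from $h(Z,M)\otimes L$ to this complex.
\end{proof}

We need two instances of Situation \ref{situ:cover}.

\begin{cons}
\label{cons:curve}
Let $C$ be a smooth connected projective curve, and let $x\in C$. We construct
a family with
$$Y=Y_2=C\qquad\text{and}\qquad Z=\{x\}.$$
Choose a smooth curve in $\Sym^2C$ which meets the diagonal transversally at
the point $2x$. Let $T$ be its base change along the \'etale squaring morphism
$\Pic^1(C)\to\Pic^2(C)$, pointed by $(2x,\mathcal{O}(x))$. After shrinking $T$,
the universal divisor $B\subset C\times T$ satisfies
$\mathcal{O}(B)\simeq\mathcal{L}^{\otimes 2}$ for a line bundle $\mathcal{L}$
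with $\mathcal{L}_0\simeq\mathcal{O}(x)$. Let $X$ be the associated double
cover. In suitable analytic coordinates near $(x,0)$, it has the equation
$y^2=z^2-t$. So $X$ is smooth. The equation of $B_0$ is the square of a section
of $\mathcal{L}_0$. Hence $X_0$ consists of two copies of $C$ meeting
transversally at $x$.
\end{cons}

\begin{cons}
\label{cons:surface}
Let $S$ be a smooth connected projective surface, and let $C\subset S$ be a
smooth curve defined by a section $s$ of a very ample line bundle
$\mathcal{L}$. Choose a section $b$ of $\mathcal{L}^{\otimes 2}$ whose divisor
is smooth and meets $C$ transversally. Let $\widetilde{S}$ be the blow-up of
$S$ at the points $s=b=0$, and identify $C$ with its strict transform. We
construct a family with
$$Y=S,\qquad Y_2=\widetilde{S}\qquad\text{and}\qquad Z=C.$$
Let $T$ be a neighbourhood of $0$ in $\mathbb{A}^1$, and let $X'$ be the double
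cover $y^2=s^2+tb$ of $S\times T$. Its branch divisor is smooth over $T^*$ by
Bertini's theorem. With $u=y-s$ and $v=y+s$, the equation of $X'$ reads
$uv=tb$. Its only singularities are the ordinary double points $u=v=t=b=0$,
where these four functions are local coordinates on the ambient space. Let $X$
be the blow-up of $X'$ along the divisor $\{v=t=0\}$. It differs from $X'$ only
over the double points, where it has the two smooth charts
$$(v,\tau,b),\ \text{with } t=v\tau,\ u=\tau b,
\qquad\text{and}\qquad
(u,\nu,t),\ \text{with } v=t\nu,\ b=u\nu.$$
The component $Y_1$ is given by $\tau=0$ in the first chart and misses the
second one, so it is isomorphic to $S$. The component $Y_2$ is given by $v=0$
in the first chart and by $t=0$ in the second one, so it is $\widetilde{S}$.
They meet transversally along the strict transform of $C$.
\end{cons}

\section{Deformation of algebraic classes}
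\label{sect:deformation}

Let $M$ be a smooth Chow motive over a complex variety $S$, realizing a local
system $\V$. For $x\in S(\C)$, we call a class in $\V_x$ \emph{algebraic} if it
is the realization of a morphism $\one\to M_x$.

\begin{thm}
\label{thm:deformation}
Assume {\rm (C)}. Suppose that $S$ is smooth, connected and projective, and
that $H^1(S,\V)=0$. Let $\alpha\in H^0(S,\V)$. If $\alpha_x$ is algebraic for
one point $x\in S(\C)$, then $\alpha_y$ is algebraic for all $y\in S(\C)$.
\end{thm}

\begin{proof}
Fix $y$. We replace $S$ by a smooth surface, cut out in $S\times\PP^3$ by very
ample divisors, which contains points over $x$ and $y$. This does not change
the fundamental group, and hence it does not change $H^1(S,\V)$. The local
system $\V$ underlies a polarizable variation of Hodge structure, so
$\V^{\vee}\simeq\V$. We may therefore replace $M$ by $M\oplus M^{\vee}$ and
assume that $M\simeq M^{\vee}$.

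\emph{Step 1: two complexes of homological motives.}
Choose a smooth very ample curve $C\subset S$ through $x$, and let
$\widetilde{S}\supset C$ be as in Construction \ref{cons:surface}. Consider the
restriction morphisms in $\Mot$
$$R=h(\widetilde{S},M)\xrightarrow{\ \beta\ }Q=h(C,M)
\xrightarrow{\ \delta\ }P=M_x,$$
and put $\rho=\delta\circ\beta$. We have
$H^1(\widetilde{S},\V)=H^1(S,\V)=0$, and $H^3(\widetilde{S},\V)=0$ by
Poincar\'e duality. So $R$ is even, and so are $P$ and $L$.

Apply Proposition \ref{prop:complex} to Constructions \ref{cons:curve} and
\ref{cons:surface}. We obtain two complexes
$$K_1=\big[P\otimes L\xrightarrow{\gamma}Q\xrightarrow{\delta}P\big]
\qquad\text{and}\qquad
K_2=\big[Q\otimes L\to R\xrightarrow{\beta}Q\big]$$
in $\Kb(\Mot)$. Each is the image of the corresponding motive $N$ under a
tensor functor. By Lemma \ref{lemma:even}, the objects $K_1[1]$ and $K_2[2]$
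are even, and $K_1^{\vee}\simeq K_1\otimes L^{-1}$.

Let $\mathcal{C}\subset\Mot$ be the full tensor subcategory generated by $L$,
$P$, $Q$ and $R$. The object $Q$ lies in the thick subcategory generated by
$K_1$, $P$ and $P\otimes L$. Hence $\Kb(\mathcal{C})$ is evenly generated, with
generators $L$, $P$, $R$ and $K_1[1]$.

\emph{Step 2: the identity \eqref{eq:identity}.}
Let $w$ be a super fibre functor on $\mathcal{C}$. Applying $w$ termwise and
taking cohomology, we obtain a super fibre functor
$$K\mapsto\bigoplus_i\Pi^iH^i(w(K))$$
on the homotopy category of $\Kb(\mathcal{C})$, where $\Pi$ is the change of
parity. It sends $K_2$ to an even space and $K_1$ to an odd space.

For $K_2$, this shows that the cokernel $H^1(w(K_2))$ of $w(\beta)$ is odd. So
the image of $w(\beta)$ contains $w(Q)^+$. Since $w(P)$ is even, $w(\delta)$
vanishes on $w(Q)^-$. Therefore
$$\rk w(\rho)=\rk w(\delta).$$
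For $K_1$, it shows that $H^0(w(K_1))$ is odd. So the sequence
$$w(P\otimes L)\to w(Q)^+\to w(P)$$
is exact in the middle, and
$$\dim w(Q)^+=\rk w(\gamma)+\rk w(\delta).$$
Finally, the equivalence $K_1^{\vee}\simeq K_1\otimes L^{-1}$ shows that the
kernel of $w(\gamma)$ and the cokernel of $w(\delta)$ have the same dimension.
Hence $\rk w(\gamma)=\rk w(\delta)$. These three equalities give
\eqref{eq:identity}.

\emph{Step 3: conclusion.}
By Theorem \ref{thm:ranks}, there is a morphism $g:P\to R$ in $\Mot$ such that
$\rho g\rho=\rho$ in Betti cohomology. Since $\alpha_x$ is algebraic, the
section
$$\alpha'=g(\alpha_x)\in H^0(\widetilde{S},\V)=H^0(S,\V)$$
is the realization of a morphism $\one\to R$. Its value at every point is thus
algebraic. We have
$$\alpha'_x=\rho g\rho(\alpha)=\rho(\alpha)=\alpha_x.$$
Since $S$ is connected, $\alpha'=\alpha$. Hence $\alpha_y$ is algebraic.
\end{proof}

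\begin{cor}
\label{cor:abelian-scheme}
Assume {\rm (C)}. Let $f:\mathcal{A}\to S$ be an abelian scheme over a smooth
connected projective complex variety, and suppose that
$H^1(S,R^{2p}f_*\Q)=0$. A global section of $R^{2p}f_*\Q$ which is algebraic on
one fibre is algebraic on all fibres.
\end{cor}

\begin{proof}
By the decomposition of Deninger and Murre \cite{DM91} (see also
\cite{AHP16}), the motive $f_*\one(p)[2p]$ has a direct summand $M$ realizing
$R^{2p}f_*\Q$. A class in $H^{2p}(\mathcal{A}_x,\Q)$ comes from a morphism
$\one\to M_x$ exactly when it is algebraic in the usual sense. Apply Theorem
\ref{thm:deformation}.
\end{proof}

\section{Families of abelian varieties over projective surfaces}
\label{sect:families}

The families used by Deligne need not satisfy the hypotheses of Corollary
\ref{cor:abelian-scheme}: the base can be noncompact, or it can be a Shimura
curve. In this section, we replace them by families which do. The statement (C)
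is not used.

\begin{situ}
\label{situ:shimura}
Let $(V,\psi)$ be a symplectic $\Q$-vector space. Consider a Shimura datum of
Hodge type with group $G\subset\mathrm{GSp}(V,\psi)$, and let $D$ be a
connected component of its domain. Thus $D$ is the Hermitian symmetric domain
of $G^{\der}$, and no $\Q$-simple factor of $G^{\der}$ is compact over $\R$. A
point $z\in D$ is a complex structure on $V_{\R}$, polarized by $\psi$ if the
sign of $\psi$ is suitably chosen. It defines an abelian variety $A_z$ with
$H_1(A_z,\Q)=V$. We fix a class $\alpha\in\bigwedge^{2p}V^{\vee}$ which is
invariant under $G^{\der}$.
\end{situ}

\begin{nota}
\label{nota:trace}
Let $E$ be a number field. An embedding $\sigma:E\to\C$ defines a $\C$-linear
projection $p_{\sigma}:(V\otimes E)_{\C}\to V_{\C}$, which sends $v\otimes a$
to $\sigma(a)v$. For $\alpha\in\bigwedge^{2p}V^{\vee}$, we set
$\alpha_E=\sum_{\sigma}p_{\sigma}^*\alpha$. This is a rational class, since
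$$\alpha_E(v_1\otimes a_1,\ldots,v_{2p}\otimes a_{2p})=
\Tr_{E/\Q}(a_1\cdots a_{2p})\cdot\alpha(v_1,\ldots,v_{2p}).$$
\end{nota}

\begin{lemma}
\label{lemma:trace}
Let $A$ be an abelian variety and let $\alpha\in H^{2p}(A,\Q)$.
\begin{enumerate}
\item If $\alpha$ is algebraic, then every rational class on $A\otimes E$ which
lies in the complex span of the classes $p_{\sigma}^*\alpha$ is algebraic.

\item The class $\alpha$ is algebraic on $A$ if and only if $\alpha_E$ is
algebraic on $A\otimes E$.
\end{enumerate}
\end{lemma}

\begin{proof}
A linear form $\ell:E\to\Q$ defines a morphism $\id\otimes\ell:A\otimes E\to A$.
The map $\ell\mapsto(\id\otimes\ell)^*\alpha$ is polynomial. If $\alpha$ is
algebraic, it takes its values in the $\Q$-vector space of algebraic classes.
Its value $p_{\sigma}^*\alpha$ at the complex point $\ell=\sigma$ then lies in
the complexification of this space. This proves (1) and the direct implication
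in (2). Conversely, the inverse image of $\alpha_E$ under $v\mapsto v\otimes 1$
is $[E:\Q]\cdot\alpha$.
\end{proof}

\begin{prop}
\label{prop:surface}
In Situation \ref{situ:shimura}, let $z_1$ and $z_2$ be distinct points of $D$.
There are a totally real field $F$, an abelian scheme $f:\mathcal{A}\to S$ over
a smooth connected projective surface, two points $x_1,x_2\in S(\C)$ and a
global section $\theta$ of $R^{2p}f_*\Q$ with the following properties.
\begin{enumerate}
\item We have $H^1(S,R^{2p}f_*\Q)=0$.

\item For $\nu=1,2$, the pair $(\mathcal{A}_{x_{\nu}},\theta_{x_{\nu}})$ is
isomorphic to $(A_{z_{\nu}}\otimes F,\alpha_F)$.
\end{enumerate}
\end{prop}

\begin{proof}
Write the simply connected cover of $G^{\der}$ as
$\widetilde{G}=\prod_i\Res_{F_i/\Q}G_i$, with $G_i$ absolutely almost simple.
The product is not empty, since $D$ is not a point. Choose a totally real field
$F$ whose degree $n\geq 3$ is prime to all the degrees $[F_i:\Q]$. Then each
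$F\otimes F_i$ is a field, and
$$G'=\Res_{F/\Q}\widetilde{G}_F=\prod_iG_i',\qquad
G_i'=\Res_{F\otimes F_i/\Q}(G_i)_{F\otimes F_i}.$$
Each $G'_i$ is almost $\Q$-simple, and $G'_i(\R)$ has at least $n$ noncompact
simple factors.

\emph{Step 1: a family over an arithmetic quotient.}
The group $G'$ acts on $V'=V\otimes F$ and preserves $\psi_F$ and $\alpha_F$.
The real embeddings of $F$ identify $V'_{\R}$ with $V_{\R}^n$ and $G'(\R)$ with
$\widetilde{G}(\R)^n$. So $D^n$ is the symmetric domain of $G'$, and it
parametrizes complex structures on $V'_{\R}$ polarized by $\psi_F$. The
diagonal point $(z,\ldots,z)$ corresponds to $A_z\otimes F$.

Choose neat arithmetic subgroups $\Gamma_i\subset G'_i(\Q)$ such that
$\Gamma=\prod_i\Gamma_i$ preserves a lattice in $V'$ and acts trivially on it
modulo $3$. The quotient $U=\Gamma\backslash D^n$ is a smooth quasi-projective
variety with fundamental group $\Gamma$ \cite{BB66}. The induced holomorphic
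map from $U$ to a fine moduli space of polarized abelian varieties is algebraic
by \cite{Bor72}. We obtain an abelian scheme over $U$, and $\alpha_F$ defines a
flat section $\theta$ of its cohomology. Let $x_{\nu}\in U$ be the image of
$(z_{\nu},\ldots,z_{\nu})$. Property (2) holds by construction.

\emph{Step 2: vanishing of the first cohomology.}
We use the following theorem of Margulis \cite{Mar91}, in the form recalled in
\cite[Theorem 1]{Sta02}. Let $\Delta$ be an irreducible lattice in a connected
semisimple Lie group with finite centre, without compact factors and of real
rank at least $2$. Then $H^1(\Delta,J)=0$ for every finite dimensional real
representation $J$ of $\Delta$.

The group $\Gamma_i$ is torsion free. So it projects isomorphically onto a
lattice in the product of the noncompact factors of $G'_i(\R)$, whose real rank
is at least $n$. This lattice is irreducible because $G'_i$ is almost
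$\Q$-simple. The theorem thus applies to each $\Gamma_i$. By the
inflation--restriction sequence, $H^1(\Gamma,J)=0$ for every finite dimensional
rational representation $J$ of $\Gamma$.

\emph{Step 3: a projective surface with fundamental group $\Gamma$.}
Let $\overline{U}$ be the Baily--Borel compactification \cite{BB66}. It is the
product of the compactifications attached to the groups $G'_i$. Since $G'_i$ is
almost $\Q$-simple, a proper rational parabolic subgroup of $G'_i$ is proper in
each real simple factor. A proper rational boundary component is therefore a
product of proper boundary components of at least $n$ irreducible domains.
Hence $\overline{U}\smallsetminus U$ has codimension at least $n\geq 3$.

Embed $\overline{U}$ in a projective space by the cube of a very ample line
bundle. Let $\Omega$ be the set of linear subspaces of codimension $\dim U-2$
which miss $\overline{U}\smallsetminus U$ and meet $U$ transversally. It is
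Zariski open in a Grassmannian. By Bertini's theorem and the bound on the
codimension, a general linear subspace through $x_1$ and $x_2$ belongs to
$\Omega$. Let $S\subset U$ be the smooth projective surface which it cuts out.

By the Lefschetz theorem for smooth quasi-projective varieties
\cite[Part II, \S1.2]{GM88}, the surface cut out by a general member of
$\Omega$ is connected, and its inclusion in $U$ induces an isomorphism of
fundamental groups. The surfaces cut out by the members of $\Omega$ form a
smooth and proper family over a connected base, which is topologically locally
trivial. So the same conclusion holds for $S$. Restricting the abelian scheme
to $S$, we get from Step 2
$$H^1(S,R^{2p}f_*\Q)=
H^1\big(\Gamma,{\textstyle\bigwedge^{2p}}(V')^{\vee}\big)=0.\qedhere$$
\end{proof}

\section{The algebraicity theorem}
\label{sect:main}

We now prove the result announced in the introduction.

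\begin{thm}
\label{thm:main}
Assume that every Chow motive over $\C$ with vanishing Betti cohomology is
zero. Then every Hodge class on a complex abelian variety is algebraic.
\end{thm}

The previous sections give the following deformation principle.

\begin{lemma}
\label{lemma:principle}
Assume {\rm (C)}. In Situation \ref{situ:shimura}, if $\alpha$ is algebraic on
$A_z$ for one point $z\in D$, then it is algebraic on $A_z$ for all $z\in D$.
\end{lemma}

\begin{proof}
Suppose that $\alpha$ is algebraic on $A_{z_1}$, and let $z_2\neq z_1$. Take
the family of Proposition \ref{prop:surface}. By Lemma \ref{lemma:trace}(2),
the class $\theta_{x_1}$ is algebraic. By Corollary \ref{cor:abelian-scheme},
so is $\theta_{x_2}$. By Lemma \ref{lemma:trace}(2) again, $\alpha$ is
algebraic on $A_{z_2}$.
\end{proof}

The rest of the proof follows Deligne \cite[\S\S4--6]{Del82} and Andr\'e
\cite{And92}.

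\begin{dfn}
Let $A$ be an abelian variety with an action of a CM field $E$, and suppose
that $V=H_1(A,\Q)$ has dimension $2p$ over $E$. We say that $A$ is of
\emph{split Weil type} if it has a polarization $\psi=\Tr_{E/\Q}\circ\,\phi$,
where $\phi$ is a skew-Hermitian form on the $E$-vector space $V$ with a
totally isotropic subspace of dimension $p$. The \emph{Weil classes} of $A$ are
the elements of the subspace $\bigwedge^{2p}_EH^1(A,\Q)$ of $H^{2p}(A,\Q)$.
\end{dfn}

\begin{lemma}
\label{lemma:weil}
Assume {\rm (C)}. The Weil classes of an abelian variety of split Weil type are
algebraic.
\end{lemma}

\begin{proof}
Let $G$ be the group of $E$-linear similitudes of $\psi$, and let $D$ be the
set of $E$-linear complex structures on $V_{\R}$ polarized by $\psi$. Then
$G^{\der}$ is the special unitary group of $\phi$. The group $G^{\der}(\R)$ is
a power of $\mathrm{SU}(p,p)$, with symmetric domain $D$, and it fixes the Weil
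classes. So we are in Situation \ref{situ:shimura}, and the given abelian
variety corresponds to a point of $D$. By Lemma \ref{lemma:principle}, it is
enough to find one point of $D$ at which the Weil classes are algebraic.

The form $\phi$ has a hyperbolic basis. Let $V_0$ be the $\Q$-span of this
basis. Then $V=V_0\otimes E$, the restriction $\psi_0$ of $\phi$ to $V_0$ is a
rational symplectic form, and
$$\psi(v\otimes a,v'\otimes a')=
\psi_0(v,v')\cdot\Tr_{E/\Q}(a\overline{a'}).$$
Choose a complex structure on $(V_0)_{\R}$ polarized by $\psi_0$. It defines an
abelian variety $A_0$ of dimension $p$, and $A_0\otimes E$ corresponds to a
point of $D$. Let $\omega\in\bigwedge^{2p}V_0^{\vee}$ be the class of a point
of $A_0$. The classes $p_{\sigma}^*\omega$ span the complexification of the
space of Weil classes. We conclude by Lemma \ref{lemma:trace}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
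By a theorem of Andr\'e \cite{And92}, every Hodge class on an abelian variety
of CM type is a sum of inverse images of Weil classes, under homomorphisms to
abelian varieties of split Weil type. (See also \cite[Theorem 1]{Mil20} and its
proof.) Lemma \ref{lemma:weil} thus proves the theorem in the CM case.

Now let $A$ be any polarized abelian variety, and let
$\alpha\in H^{2p}(A,\Q)$ be a Hodge class. Let $G$ be the Mumford--Tate group
of $A$, and let $D$ be the orbit of the complex structure of $A$ under the
identity component of $G^{\der}(\R)$. We are in Situation \ref{situ:shimura}.
Since $G^{\der}$ fixes $\alpha$, it is a Hodge class on $A_z$ for every
$z\in D$. By \cite{Mum69} (see also \cite[\S6]{Del82}), there is a point
$z\in D$ for which $A_z$ is of CM type. The class $\alpha$ is algebraic on this
$A_z$, and hence on $A$ by Lemma \ref{lemma:principle}.
\end{proof}

\begin{cor}
\label{cor:ayoub}
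Let $k$ be a subfield of $\C$, for instance $k=\Q$. Each of the following
statements implies the Hodge conjecture for all complex abelian varieties.
\begin{enumerate}
\item The Betti realization is conservative on $\DM_{\ct}(k)$.

\item The motivic realization from $\DM_{\ct}(k)$ to comodules over the motivic
Hopf algebra of Betti cohomology is faithful, as predicted by
\cite[Conjecture 4.12]{Ayo23}.
\end{enumerate}
\end{cor}

\begin{proof}
A comodule whose underlying complex is acyclic is zero, so (2) implies (1). We
show that (1) implies (C). Let $N$ be a Chow motive over $\C$ without
cohomology. It is the inverse image of a smooth Chow motive $\mathcal{N}$ over
a smooth connected $k$-variety $U$, with structural morphism $\pi$. The
$\ell$-adic realization of $\mathcal{N}$ is lisse and vanishes at one point. So
all the fibres of $\mathcal{N}$ have zero cohomology, and the constructible
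motive $\pi_*(\mathcal{N}\otimes\mathcal{N}^{\vee})$ has zero Betti
realization. By (1), this motive is zero. Hence $\End(\mathcal{N})=0$, and
$N=0$.
\end{proof}

\begin{rmk}
For a given Hodge class, the proof applies Lemma \ref{lemma:even} to finitely
many motives $N$. The conclusion of that lemma also holds if $N$ is finite
dimensional in the sense of Kimura, because a finite dimensional Chow motive
without cohomology is zero \cite{Kim05}. So the proof gives the following
unconditional statement. If some Hodge class on an abelian variety is not
algebraic, then one of the motives $N$ obtained from Constructions
\ref{cons:curve} and \ref{cons:surface} is not finite dimensional, although its
cohomology lies in a single degree.
\end{rmk}

\end{document}
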